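\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\title[Navier--Stokes blow-up on hyperbolic space]{Finite time blow-up for the Navier--Stokes equations with a smooth force on hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\mathrm{tan}}

\begin{document}

\begin{abstract}
We prove that negative curvature does not prevent the breakdown of viscous incompressible flows. On the hyperbolic space $\mathbb H^3$ there is a smooth compactly supported force for which the solution of the Navier--Stokes equations starting from rest becomes unbounded in finite time. Its energy can be kept arbitrarily small.

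The same holds on every three-manifold whose sectional curvature is constant on some open set.

The proof starts from the leading profile of OpenAI's Euclidean construction. We modify it to meet a momentum condition which appears only when the curvature is not zero.
\end{abstract}
\maketitle

\section{Introduction}

We ask whether a viscous incompressible fluid filling a negatively curved space can develop a singularity. We begin with what is known in $\mathbb R^3$, where the velocity $u$ and the pressure $p$ of a fluid driven by a force $F$ solve
\[
\partial_tu+(u\cdot\nabla)u+\nabla p=\Delta u+F,\qquad \dive u=0 .
\]
The weak solutions of Leray \cite{Leray} exist for all times. The strong solutions of Fujita and Kato \cite{FK,Kato} are unique, and they are global when the data are small in a critical space such as $L^3$. Leray solutions need not be unique: see \cite{ABC} with a singular force, and \cite{HWY,HQSZ} without force. Concerning regularity, OpenAI \cite{OAI} constructed in 2026 a smooth compactly supported force for which the flow starting from rest blows up. Lei and Ren gave an exposition \cite{LR1,LR2} and a simplified proof \cite{LR3}. An unforced Euclidean example has been announced by Alp\"oge and Buckmaster, as reported in \cite{LR3}.

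On a Riemannian manifold the equations were formulated by Ebin and Marsden \cite{EM}. Curvature can change their behaviour, as the non-uniqueness examples on the hyperbolic plane show \cite{CC,KM}. Pierfelice \cite{P} developed the Fujita--Kato theory on a class of non-compact manifolds with negative Ricci curvature, modelled on hyperbolic space. There the Stokes semigroup decays exponentially, and so do small solutions. This theory was continued in \cite{B,CF,WB}. In dimension three all these global results require smallness. To our knowledge it was not known whether a solution of finite energy with smooth data and force can blow up on any manifold of this class.

We show that it can, on $\mathbb H^3$ itself (Theorem \ref{main}). This is the hyperbolic counterpart of the breakdown statement (C) in \cite{Fef}. The theorem also covers all hyperbolic three-manifolds and the sphere.

The result does not follow from the Euclidean one by localization. A manifold with negative Ricci curvature has no flat open set. The curvature terms are of lower order, but they are unbounded on the singular flow, so they cannot be put into the force. A stability argument cannot absorb them either, because the construction depends on instabilities which grow faster than any power of the scale. There is also a new compatibility condition. A compactly supported incompressible flow in $\mathbb R^3$ has zero linear momentum, whereas in curved space the collapsing vortex carries momentum along its axis. With a smooth force this momentum must be a smooth function of time.

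We take one result from \cite{OAI,LR1}, namely the existence of the leading self-similar profile (Theorem \ref{euclid}). The remaining steps are proved here. The method of Section \ref{osc} is due to OpenAI \cite{OAI}, see also \cite{LR2}. It consists of pulses which grow and then decay, an auxiliary variable which separates them, and a cycle of four corrections. Matching radial moments and expanding analytically near the axis are also ideas of \cite{OAI}. The new points are the momentum condition and its solution, the curved axisymmetric flow to all orders, and a version of the cycle which respects the curved conservation laws.

The paper is arranged as follows. Section \ref{geo} fixes coordinates and scales. In Section \ref{eqs} we write the equations and state the theorem. In Section \ref{axi} we build an axisymmetric flow whose principal error is the divergence of a stress. In Section \ref{osc} we cancel the error to infinite order by oscillations. The theorem is proved in Section \ref{end}, and Section \ref{rem} discusses the role of the curvature.

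\section{Geometry near a geodesic}\label{geo}

\subsection{Cylindrical coordinates}
Let $(M,g)$ have dimension three and constant sectional curvature $\kappa$ near a point $o$. Around a geodesic through $o$ there are coordinates in which $o=\{r=z=0\}$ and
\begin{equation}\label{metric}
g=c^{-1}dr^2+r^2d\theta^2+c\,dz^2,\qquad c=1-\kappa r^2 .
\end{equation}
On $\mathbb H^3$, $r$ is the hyperbolic sine of the distance to the geodesic. The volume form is the Euclidean one, $r\,dr\,d\theta\,dz$, so the Riemannian and Euclidean divergences agree. The fields $\partial_\theta$ and $\partial_z$ are Killing fields.

Components of vectors and of $1$-forms refer to the Euclidean frame $e_r=\partial_r$, $e_\theta=r^{-1}\partial_\theta$, $e_z=\partial_z$. We write $u_\tg=(u_\theta,u_z)$. In these coordinates, dot products, $\curl$, $\Delta$ and $u\cdot\nabla$ are Euclidean. An axisymmetric divergence free field is given by its swirl $u_\theta$ and a stream function $\psi$, with $(u_r,u_z)=r^{-1}(-\partial_z\psi,\partial_r\psi)$.

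\subsection{Similarity variables}
Let $0<h<1/100$ be the number given by Theorem \ref{euclid} below. Put $A=\frac12+h$, $D=\frac12-h$ and $\tau=1-t\ge0$. For $(\tau,z)\ne(0,0)$ the relations
\[
\tau=q(1-\eta^2),\qquad z=q^D\eta,\qquad X=\frac{r^2}{2q}
\]
define smooth functions $q\asymp\tau+|z|^{1/D}$, $\eta\in[-1,1]$ and $X$. A function is \emph{homogeneous of degree $\beta$} if it equals $q^\beta G$, with $G$ smooth in $(\sqrt X,\eta)$ up to $\eta=\pm1$. We have
\begin{equation}\label{chain}
\begin{aligned}
\partial_t(q^\beta G)&=\frac{q^{\beta-1}}{1-2h\eta^2}\big(-\beta+D\eta\partial_\eta+X\partial_X\big)G,\\
\partial_z(q^\beta G)&=\frac{q^{\beta-D}}{1-2h\eta^2}\big(2\beta\eta+(1-\eta^2)\partial_\eta-2\eta X\partial_X\big)G .
\end{aligned}
\end{equation}

\subsection{Orders}
Set $\eps=q^h$. We use $q^{1/2}$ as the unit of length and $q^{-A}$ as the unit of velocity. The other units follow by dimension: $q^{1+h}$ for time, $q^{-2A}$ for pressure and stress, $q^{-2A-1/2}$ for force, $q^{3/2-2A}$ for $\int r^2u_\theta u_z\,dr$, and so on.

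On a bounded range of $X$, a quantity has \emph{order $\alpha$} if, after division by its unit, it is $O(\eps^\alpha|\log q|^m)$ together with each derivative in $(\log q,\sqrt X,\eta)$. The exponent $m$ may depend on the derivative. Thus $\partial_r$ preserves the order, while $\partial_t$ and $\partial_z$ raise it by one. The viscosity has order $1$, and $\kappa r^2$ has order $1/h>100$.

A function is \emph{flat} if each of its space-time derivatives is $O((q+r^2)^n)$ for every $n$. We fix a smooth function $\chi$ on $[0,\infty)$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

\section{The Navier--Stokes equations in constant curvature}\label{eqs}

As in \cite{EM,P}, the viscous term is $Lu=(\dive\mathcal L_ug)^\sharp$, where $\mathcal L$ is the Lie derivative. On divergence free fields $L$ is the Bochner Laplacian plus the Ricci operator. We consider
\begin{equation}\label{NS}
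\partial_tu+\nabla_uu+\grad p=Lu+F,\qquad \dive u=0,\qquad u|_{t=0}=0 .
\end{equation}
A \emph{Leray solution} is a weakly continuous divergence free field $u\in L^\infty_{\rm loc}L^2\cap L^2_{\rm loc}H^1$ which satisfies \eqref{NS} against compactly supported divergence free test fields, and for which
\begin{equation}\label{energy}
\|u(t)\|_{L^2}^2+\int_0^t\|\mathcal L_ug\|_{L^2}^2\le2\int_0^t(F,u)_{L^2}.
\end{equation}
Our main result is the following.

\begin{theorem}[Blow-up]\label{main}
Let $M$ be $\mathbb H^3$ or, more generally, a complete Riemannian three-manifold with constant sectional curvature on an open set $\mathcal V$. Let $o\in\mathcal V$ and $0<\delta<1$. There are a force $F\in C_c^\infty((1-\delta,1+\delta)\times\mathcal V)$ with $\|F\|_{L^1L^2}\le\delta$, and a smooth solution $(u,p)$ of \eqref{NS} on $[0,1)\times M$, supported in a fixed compact subset of $\mathcal V$, with the following properties.
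\begin{itemize}
\item[i)] $\sup_{t<1}\|u(t)\|_{L^2}\le\delta$ and $\nabla u\in L^2((0,1)\times M)$.
\item[ii)] The solution extends smoothly to $t=1$ away from $o$. For some $c_0>0$ and all $t$ close to $1$,
\[
\|u(t)\|_{L^\infty}\ge c_0(1-t)^{-\frac12-h},\qquad \|u(t)\|_{L^3}^3\ge c_0(1-t)^{-4h}.
\]
\item[iii)] Every Leray solution of \eqref{NS} equals $u$ on $[0,1)$. In particular none of them is smooth on $[0,1]\times M$.
\end{itemize}
\end{theorem}

The main task is to make the residual
\[
\cN(u,p)=(\partial_tu+\nabla_uu-Lu)^\flat+dp
\]
flat for a singular divergence free field $u$. Let $\cN^0$ be the same expression for the Euclidean metric. In the Cartesian coordinates $(x_1,x_2,z)$ associated with \eqref{metric}, $g_{ij}-\delta_{ij}$ is an analytic function of $(x_1,x_2)$ which is $O(r^2)$. Hence
\begin{equation}\label{pert}
\cN-\cN^0=O_2\,\partial_tu+O_2\,(u\cdot\nabla u)+O_1\,u\otimes u+O_2\,\partial^2u+O_1\,\partial u+O_0\,u .
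\end{equation}
Here $O_i$ denotes rotation invariant tensors, analytic in $(x_1,x_2)$ and $O(r^i)$. Each term carries a factor of order $1/h$ relative to a term of Euclidean type.

We also need two exact identities. Let $\Sigma=u^\flat\otimes u^\flat+pg-\mathcal L_ug$. For a Killing field $Y$ we have $\cN(Y)=\partial_tg(u,Y)+\dive\Sigma(Y,\cdot)^\sharp$. Taking $Y=\partial_\theta$ and $Y=\partial_z$ gives, up to derivatives in $\theta$,
\begin{equation}\label{cons}
\begin{aligned}
r^2\cN_\theta&=\partial_t(r^2u_\theta)+\partial_r\big(r^2u_ru_\theta-cr^3\partial_r(u_\theta/r)\big)+\partial_zB_\theta,\\
r\cN_z&=\partial_t(rcu_z)+\partial_r\big(rcu_ru_z-rc^2\partial_ru_z-r\partial_zu_r\big)+\partial_zB_z,
\end{aligned}
\end{equation}
where
\[
B_\theta=r^2\big(u_\theta u_z-c^{-1}\partial_zu_\theta\big),\qquad
B_z=r\big(cu_z^2+p-2\partial_zu_z-c^{-1}c'u_r\big).
\]
The axial momentum density $rcu_z$ differs from the mass flux density $ru_z$ when $\kappa\neq0$.

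Finally, a pure swirl $u=r\Omega(t,r)e_\theta$ with $p=p(t,r)$ has zero residual if and only if
\begin{equation}\label{swirl}
\partial_t\Omega=r^{-3}\partial_r(cr^3\partial_r\Omega),\qquad \partial_rp=r\Omega^2 .
\end{equation}

\section{The axisymmetric flow}\label{axi}

\subsection{The Euclidean profile}
A \emph{profile} consists of two functions $v,w$, homogeneous of degree $-A$, and of an axis pressure $p|_{r=0}$, homogeneous of degree $-2A$. We require $\Omega=v/r$ and $w$ to be smooth in $X$ up to $X=0$. Its cumulative moments are
\[
(M_1,\dots,M_6)=\int_0^r\Big(rw,\ r^2v,\ r^2vw,\ r\big(w^2-\tfrac12v^2\big),\ \frac{v^2}r,\ r^3w\Big)\,dr .
\]
They determine the radial velocity $a=-r^{-1}\partial_zM_1$ and the pressure $p=p|_{r=0}+M_5$. The shear is $S=(r\partial_r\Omega,\partial_rw)$, and the stress $T$ is
\begin{equation}\label{stress}
\begin{aligned}
T_\theta&=S_\theta-av-r^{-2}(\partial_tM_2+\partial_zM_3),\\
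T_z&=S_z-aw-r^{-1}(\partial_tM_1+\partial_zM_4)-\tfrac r2\partial_zp .
\end{aligned}
\end{equation}
It has order $1$. Put $\cD T=r^{-2}\partial_r(r^2T_\theta)e_\theta+r^{-1}\partial_r(rT_z)e_z$. By \eqref{pert} and \eqref{cons}, for the divergence free field $u=(a,v,w)$,
\begin{equation}\label{lead}
\cN_r(u,p)\ \text{has order }2,\qquad \cN_\tg(u,p)+\cD T\ \text{has order }3 .
\end{equation}

Let $s=S/|S|$, $s^\perp=(-s_z,s_\theta)$ and $f=-2\Omega s_\theta$. The shear is \emph{unstable} if $0<f<|S|$; this is the criterion of Leibovich and Stewartson \cite{LS}. We then put $\Lambda=(|S|/f-1)^{1/2}$. The \emph{cone condition} is
\begin{equation}\label{cone}
-T\cdot s-\Lambda|T\cdot s^\perp|\ge c_1|T|\quad\text{for some constant }c_1>0 .
\end{equation}

\begin{theorem}[OpenAI]\label{euclid}
There are $0<h<1/100$, numbers $0<X_a<X_b$ and a profile such that, for all $|\eta|\le1$:
\begin{itemize}
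\item[i)] $T\ne0$ exactly when $X_a<X<X_b$. On $[X_a,X_b]$ the shear is unstable and \eqref{cone} holds.
\item[ii)] For $X\ge X_b$ we have $w=M_1=0$, $\Omega=r^{-2-2h}H_0(\tau/r^2)$ and $p=-\int_r^\infty r\Omega^2\,dr$. Here $H_0$ is smooth and positive on $[0,\infty)$, and $\Omega$ solves \eqref{swirl} with $c=1$.
\item[iii)] On $[0,X_a]$ the functions $q^{1+h}\Omega$, $q^Aw$, $q^{2A}p$ are smooth in $X$ and holomorphic in $\eta$ on a complex neighbourhood of $[-1,1]$.
\item[iv)] On an interval $I\Subset(X_a,X_b)$ we have $w=0$ and $v=q^{-A}A_*(\eta)X^{-1/2-\mu}$, with $A_*>0$ and $\mu>0$.
\end{itemize}
\end{theorem}

This is the leading flow of \cite[Theorem 4.6]{OAI}. In our sign convention it is described in \cite[Theorems 1.1, 1.2 and Section 1.4]{LR1}, where $(\lambda,\delta,R,Z)$ stands for $(q^{1/2},2h,X,\eta)$. The uniform inequality \eqref{cone} and property iv) are stated there for the corrected flow; they pass to the leading profile as $\lambda\to0$. We mark the quantities of this profile with a star.

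Given $0<X_-<X_a$ and $X_+>X_b$, we call $\{X_-<X<X_+\}$ the \emph{annulus}, and we set on it
\[
\zeta=\exp\Big(-\frac1{X-X_-}-\frac1{X_+-X}\Big),\qquad d=\min(1,X-X_-,X_+-X).
\]
We extend $\zeta$ by zero. The class $\cM^\alpha$ consists of the axisymmetric quantities which vanish outside the annulus and satisfy the bounds of order $\alpha$ with an additional factor $\zeta d^{-m}$. A radial primitive of an element of $\cM^\alpha$ with zero integral is again in $\cM^\alpha$, as one sees by integrating from the nearer edge. A \emph{bump} is a function of $X$ in $C_c^\infty(I)$. The \emph{total moments} $\overline M_i$ are the values of $M_i$ at $X=X_+$.

The two results of this section are the following.

\begin{prop}[Adapted profile]\label{adapt}
There are $X_\pm$ and a profile with the following properties.
\begin{itemize}
\item[i)] $v-v^*$, $w-w^*$ and $p-p^*$ are in $\cM^0$, and $a-a^*$ and $T$ are in $\cM^1$.
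\item[ii)] On $[X_-,X_+]$ the shear is unstable, \eqref{cone} holds, and $|T|\ge c_1q^{-1-h}\zeta$.
\item[iii)] $\overline M_1=0$ and $\overline M_6=\partial_zK$, where $K(t,z)$ is homogeneous of degree $2-2h$.
\item[iv)] The differential of $(\overline M_1,\dots,\overline M_6)$ with respect to $(v,w)$ is invertible, for every $\eta$, on a fixed six-dimensional space of pairs of bumps.
\end{itemize}
\end{prop}

\begin{prop}[Curved background]\label{back}
For small $q_0$ there are a smooth axisymmetric divergence free field $u_B$ and a pressure $p_B$ on
\[
\mathcal O=\{t\le1,\ q<q_0,\ r^2<4X_+q_0\}\setminus\{(1,o)\}
\]
such that $\cN(u_B,p_B)=-\cD T+E+(\text{flat})$ with $E\in\cM^2$. Up to flat terms,
\begin{equation}\label{mom}
\int r^2E_\theta\,dr=\partial_zJ_\theta,\qquad \int rE_z\,dr=\partial_zJ_z,
\end{equation}
where $J_\theta(t,z)$ and $J_z(t,z)$ have order $2$. For $X\le X_+$, the swirl, stream function and pressure differ from those of the adapted profile by terms of order $2$. For $X\ge X_+$, the stream function vanishes and $u_B=r\Omega_{\rm out}(t,r)e_\theta$, with $\Omega_{\rm out}=\Omega^*(1+O(r^2))$.
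\end{prop}

\subsection{Proof of Proposition \ref{adapt}}
We use an elementary fact several times.

\begin{lemma}\label{fuchs}
If $\beta\notin\mathbb Z$ and $G$ is smooth on $[0,y_0)$, then $yH'-\beta H=G$ has exactly one smooth solution on $[0,y_0)$.
\end{lemma}
\begin{proof}
The Taylor series of $H$ is determined by the equation. By Borel's lemma we may assume that $G$ vanishes to infinite order at $0$. Then $H=y^\beta\int_0^yy^{-\beta-1}G\,dy$ is a smooth solution. It is unique because $y^\beta$ is not smooth.
\end{proof}

\emph{Step 1: changing the moments.} For the starred profile and variations supported in $I$, the differentials of $\overline M_1,\overline M_6,\overline M_3$ test the variation of $w$ against nonzero multiples of $r$, $r^3$, $r^{1-2\mu}$. Those of $\overline M_2,\overline M_4,\overline M_5$ test the variation of $v$ against nonzero multiples of $r^2$, $r^{-2\mu}$, $r^{-2-2\mu}$. In each group the powers are distinct. Multiply the corresponding powers of $\sqrt X$ by a nonnegative bump which is not identically zero. We get six variations on which the differential is invertible, since Gram matrices of independent functions are invertible.

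By the implicit function theorem, every smooth change of the normalized total moments which is small in $C^1([-1,1])$ is produced by these variations, with coefficients which are smooth in $\eta$ and small in $C^1$. This remains true, uniformly, after a small smooth change of the profile. Formula \eqref{stress} contains only one derivative in $\eta$. So the normalized stress and shear change little in the uniform norm.

\emph{Step 2: the axial momentum.} Let $\beta=2-2h$, and write $\overline M{}_6^*=q^{\beta-D}G(\eta)/(1-2h\eta^2)$. By \eqref{chain}, the equation $\partial_z(q^\beta K_0(\eta))=\overline M{}^*_6$ reads
\begin{equation}\label{ode}
(1-\eta^2)K_0'+2\beta\eta K_0=G .
\end{equation}
Apply Lemma \ref{fuchs} with $y=1-\eta^2$ near each endpoint. We get a smooth solution $K_+$ on $(-1,1]$ and a smooth solution $K_-$ on $[-1,1)$. They satisfy
\begin{equation}\label{gap}
K_+-K_-=\Gamma(1-\eta^2)^\beta
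\end{equation}
for a constant $\Gamma$, which has no reason to vanish. For small $\delta_1>0$ set
\[
K_0=K_-+\chi\Big(\frac{1-\eta}{\delta_1}\Big)(K_+-K_-).
\]
This function is smooth on $[-1,1]$. It solves \eqref{ode} with $G$ replaced by
\[
G+\Gamma(1-\eta^2)^{\beta+1}\,\partial_\eta\Big[\chi\Big(\frac{1-\eta}{\delta_1}\Big)\Big].
\]
The added term is smooth, and its $C^1$ norm is $O(\delta_1^{\beta-1})$. This tends to zero because $\beta>1$. We put $K=q^\beta K_0$ and take as targets
\begin{equation}\label{target}
\overline M_i=\overline M{}_i^*\quad(1\le i\le5),\qquad \overline M_6=\partial_zK .
\end{equation}

\emph{Step 3: the edges.} Let $X_-=X_a-d_0$ and $X_+=X_b+d_0$. For small $d_0$ the starred shear is unstable on $[X_-,X_+]$, and the two collars $[X_-,X_a+d_0]$ and $[X_b-d_0,X_+]$ avoid $\overline I$. Let $\varphi(X)$ be smooth, equal to $-1$ on the first collar, to $1$ on the second, and to $0$ on $I$. Add $\delta_2q^{-A}\varphi\zeta s^*$ to $(v^*,w^*)$, keeping the axis pressure. Then use Step 1 to reach \eqref{target}.

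The moments $M_1,\dots,M_5$ are unchanged at both $X_-$ and $X_+$. So $a$, $p$ and $T$ are unchanged outside the annulus, and integration from the nearer edge gives i). On the collars, \eqref{stress} gives
\[
T-T^*=-\delta_2q^{-A}\big(|\partial_r\zeta|\,s^*+O(q^{-1/2}\zeta)\big),
\]
with a constant independent of $d_0,\delta_1,\delta_2$. There $|\partial_X\zeta|\ge\zeta/(8d_0^2)$. Fix $d_0$ so small that $T-T^*$ satisfies the cone condition of the starred shear on the collars. The left side of \eqref{cone} is superadditive in $T$. For the starred shear it is therefore at least $c_2(|T^*|+|T-T^*|)$, with $c_2>0$ independent of $\delta_2$. This also gives $|T|\gtrsim\delta_2q^{-1-h}\zeta$. Passing to the new shear changes the left side of \eqref{cone} by $O(\delta_2)|T|$. So ii) holds on the collars for small $\delta_2$.

Between the collars $q^{1+h}|T^*|$ has a positive lower bound, and ii) follows from Step 1 for small $\delta_1,\delta_2$. Property iii) follows from \eqref{target}, and iv) is an open condition. \qed

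\subsection{Proof of Proposition \ref{back}}
We first solve the curved equations to infinite order in the two regions where $T^*=0$.

\begin{lemma}[Near the axis]\label{core}
On $X\le X_a$ there is a smooth axisymmetric pair $(u_{\rm in},p_{\rm in})$, with $\dive u_{\rm in}=0$ and flat residual. Its swirl, stream function and pressure differ from the starred ones by terms of order $2$.
\end{lemma}
\begin{proof}
Add to $(\Omega^*,w^*,p^*)$ a formal series
\[
\sum_\beta q^\beta\big(q^{-1-h}Y_{\beta,1},\ q^{-A}Y_{\beta,2},\ q^{-2A}Y_{\beta,3}\big)(X,\eta),
\]
where $\beta$ runs over the discrete set of numbers $ih+j/2\ge2h$ with $i,j\in\mathbb N$. The radial velocity is given by incompressibility. The terms of lowest degree in the equations are $\partial_rp-r\Omega^2$, and \eqref{cons} with $c=1$ and without the viscous terms containing $\partial_z$. The starred profile makes these vanish. All other terms raise the degree by one of the numbers $\beta$, by \eqref{pert} and \eqref{cons}.

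At the index $\beta$ we thus get a linear system whose sources depend only on smaller indices. We impose zero values on the axis. The radial equation gives $\partial_XY_3=2q^{1+h}\Omega^*Y_1+(\text{known})$, which eliminates $Y_3$. For $Y=(Y_1,Y_2)$ there remains
\begin{equation}\label{volt}
X\partial_X^2Y_i+b_i\partial_XY_i=(\mathcal RY)_i+G_i,\qquad (b_1,b_2)=(2,1).
\end{equation}
By \eqref{chain}, $\mathcal RY$ is a linear combination of $Y$, $X\partial_XY$, $\partial_\eta Y$ and of averages $X^{-1}\int_0^X$ of such combinations. The coefficients, and by induction $G$, are smooth in $X\in[0,X_a]$ and holomorphic in $\eta$ near $[-1,1]$.

The inverse $\mathcal G$ of the left side of \eqref{volt} is given by $\partial_XY_i=\int_0^1y^{b_i-1}G_i(yX)\,dy$ and $Y(0)=0$. If $|G|\le X^{j-1}$ and $1\le j\le n$, then
\[
|\mathcal GG|+n^{-1}|X\partial_X\mathcal GG|\le CX^j/j^2 .
\]
To estimate $(\mathcal G\mathcal R)^{n-1}\mathcal GG$, shrink the complex neighbourhood by $\varrho/n$ at each application of $\mathcal R$, with $\varrho$ fixed and small. By Cauchy's inequality each application costs $Cn/\varrho$. So this term, and $n^{-1}X\partial_X$ of it, are bounded by $(Cn/\varrho)^n/(n!)^2$. The Neumann series converges on all of $[0,X_a]$, and its sum is holomorphic in $\eta$ on a smaller neighbourhood. If the right side of \eqref{volt} is $C^j$ in $X$, then $Y$ and $X\partial_XY$ are $C^{j+1}$. Hence $Y$ is smooth.

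Finally, multiply the swirl, stream function and pressure of index $\beta$ by $\chi(q/q_\beta)$, with $q_\beta\to0$ fast enough, and sum. The sum has the formal series as its asymptotic expansion, with all derivatives. Its residual is therefore flat.
\end{proof}

\begin{lemma}[Exterior]\label{ext}
On $X\ge X_b$ there are smooth functions $\Omega_{\rm out},p_{\rm out},\Pi$ of $(t,r)$ which satisfy \eqref{swirl} and $\partial_r\Pi=rp_{\rm out}$ up to flat errors. They have asymptotic expansions in terms $r^eH(\tau/r^2)$, with $H$ smooth on $[0,\infty)$ and, respectively,
\[
e=2j-2-2h,\qquad e=2j-2-4h,\qquad e=2j-4h\qquad(j\ge0).
\]
The first terms of $\Omega_{\rm out}$ and $p_{\rm out}$ are $\Omega^*$ and $p^*$.
\end{lemma}
\begin{proof}
The first equation in \eqref{swirl} is
\[
\partial_t\Omega-r^{-3}\partial_r(r^3\partial_r\Omega)=-\kappa\, r\partial_r(r\partial_r+4)\Omega .
\]
Starting from $\Omega^*$, each new term $r^eH(y)$, with $y=\tau/r^2$, must solve
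\[
4y^2H''+(1-4ey)H'+e(e+2)H=G
\]
with a known smooth $G$. This equation determines a Taylor series with $H(0)=0$. By Borel's lemma we may then assume that $G$ vanishes to infinite order at $0$. We solve
\[
H'(y)=\int_0^y\exp\Big(\frac1{4y}-\frac1{4x}\Big)\big(G+4exH'-e(e+2)H\big)(x)\,\frac{dx}{4x^2},\qquad H(0)=0 .
\]
The kernel has mass one. So on a small interval the right side is a contraction for every norm $\sup y^{-n}|H'|$. The solution vanishes to infinite order at $0$, and so do its derivatives by the equation. It extends to all $y>0$.

The series for $p_{\rm out}$ and $\Pi$ are obtained by taking primitives term by term. Indeed $\partial_r(r^eH)=r^{e-1}(eH-2yH')$, and Lemma \ref{fuchs} applies since $e/2\notin\mathbb Z$. Its uniqueness statement identifies the first pressure term with $p^*$. On $X\ge X_b$ we have $y\le1/(2X_b)$. We sum the three series there with cut-offs $\chi(r/r_j)$, where $r_j\to0$ fast enough.
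\end{proof}

\emph{Gluing.} Let $\chi_{\rm in}(X)$ be supported in $X<X_a$ and equal to $1$ near $[0,X_-]$. Let $\chi_{\rm out}(X)$ be supported in $X>X_b$ and equal to $1$ near $[X_+,\infty)$. To the swirl, stream function and pressure of the adapted profile, add $\chi_{\rm in}$ times the corrections of Lemma \ref{core}, and $\chi_{\rm out}$ times those of Lemma \ref{ext}. The stream function still vanishes for $X\ge X_+$, so $\int ru_z\,dr=0$ and $\int r^3u_z\,dr=-2\int r\psi\,dr$. Adding to $\psi$ a multiple of a bump, of order $2$, we restore $\int r^3u_z\,dr=\partial_zK$. Hence, exactly,
\begin{equation}\label{axial}
\int rcu_z\,dr=-\kappa\,\partial_zK .
\end{equation}
Call the result $(u_B,p_B)$ and put
\[
E=\cN(u_B,p_B)+\cD T-\chi_{\rm in}\cN(u_{\rm in},p_{\rm in})-\chi_{\rm out}\cN(r\Omega_{\rm out}e_\theta,p_{\rm out}).
\]
The last two terms are flat, and $E$ vanishes outside the annulus. By \eqref{lead} and \eqref{cons}, $E_r$ has order $2$ and $E_\tg$ has order $3$. Near the edges every term of $E$ contains one of the quantities in Proposition \ref{adapt} i). So $E_r\in\cM^2$ and $E_\tg\in\cM^3$.

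\emph{Angular momentum.} The function $G=\int r^2E_\theta\,dr$ has order $3$, that is, size $q^h$ up to logarithms. Put $G_1(q,\eta)=\int_0^1y^DG(yq,\eta)\,dy$. Since $\tau\partial_\tau+Dz\partial_z=q\partial_q$ on functions of $(q,\eta)$,
\[
G=-\partial_t(\tau G_1)+\partial_z(DzG_1).
\]
Add to $u_B$ a swirl $v_1$, a multiple of a bump, with $\int r^2v_1\,dr=\tau G_1$. It has order $2$, so the preceding properties are kept. By \eqref{cons} the first identity in \eqref{mom} now holds. The function $J_\theta$ is $DzG_1$ plus the change of $\int B_\theta\,dr$, and it has order $2$.

\emph{Axial momentum.} Integrate the second identity in \eqref{cons} from $0$ to $r_+=\sqrt{2qX_+}$. At $r_+$ the components $u_r,u_z$ vanish to infinite order, and $B_z=rp_{\rm out}$. By \eqref{axial}, the second identity in \eqref{mom} holds with
\[
J_z=-\kappa\,\partial_tK+\int_0^{r_+}B_z\,dr-\Pi(t,r_+).
\]
The first term has order $1/h$. Thus $J_z$ is the sum of a homogeneous function $q^{-2h}G_2(\eta)$ and a term of order $2$. Since $\partial_zJ_z$ has order $3$, we must have $\partial_z(q^{-2h}G_2)=0$. By \eqref{chain}, $G_2$ is a multiple of $(1-\eta^2)^{-2h}$. As $G_2$ is bounded, it is zero. \qed

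\section{Oscillatory corrections}\label{osc}

From now on $v,w,\Omega,S,T$ refer to the adapted profile. This section proves:

\begin{theorem}\label{local}
For small $q_0$ there is a smooth pair $(u,p)$ on $\mathcal O$, equal to $(u_B,p_B)$ outside the annulus, such that $\cN(u,p)$ is flat. The velocity has the form $u=\curl\Psi+\tilde ve_\theta$, where $\tilde v$ is axisymmetric and $\Psi=0$ for $X\ge X_+$. On $X\le X_+$ the fields $\Psi$, $\tilde ve_\theta$, $p$ are bounded in their units, and each space-time derivative costs at most a factor $C\eps^{-1/2}$.
\end{theorem}

\subsection{A fast variable}
Define $Q_j$ by $Q_j^{1+h}=2^{-j}j^{-2}$. On the annulus we let all fields depend on an extra variable $\vartheta\in\mathbb R$, with period $2^{-j}$ wherever $q\le Q_j$. At the end we substitute
\begin{equation}\label{subst}
\vartheta=t+\rho(r),\qquad \rho(r)=r^{2+2h-h/50}.
\end{equation}
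Accordingly, in all equations $\partial_t$ and $\partial_r$ now stand for $\partial_t+\partial_\vartheta$ and $\partial_r+\rho'\partial_\vartheta$. The identities of Section \ref{eqs} remain valid, since one may add any constant to the right side of \eqref{subst}.

The definitions of order and of $\cM^\alpha$ now use the derivatives in $(\log q,\sqrt X,\eta)$ at fixed $\vartheta$, together with $q^{1+h}\partial_\vartheta$. Flat terms are flat uniformly in $\vartheta$. We write $\langle\cdot\rangle$ for the mean in $\theta$ and $\vartheta$, taken component by component. A quantity is \emph{slow} if it depends on neither variable.

Choose functions $\chi_j(q)$ supported in $(Q_{j+1},Q_{j-1})$, with bounded derivatives in $\log q$ and $\sum\chi_j^2=1$. On the support of $\chi_j$ we compute the units and $\eps$ with $Q_j$ in place of $q$; this does not change the orders. We put
\[
N=j^2,\qquad k=\eps^{-1/2},\qquad x=(R,Z,\hat\tau)=(rQ_j^{-1/2},\,zQ_j^{-D},\,\tau Q_j^{-1}).
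\]
Choose $\phi\in C_c^\infty((-1,1)^3)$ with $\sum_{\mathbf i\in\mathbb Z^3}\phi(\cdot-\mathbf i)^2=1$. A \emph{label} is a triple $\gamma=(j,\mathbf i,\pm)$ for which the support of $\chi_\gamma=\chi_j(q)\phi(N^2x-\mathbf i)$ meets the annulus. We take $q_0$ so small that only large $j$ occur.

Choose sixteen disjoint closed intervals of length $1/100$ in $(\frac25,\frac35)$, one for each value of $(\mathbf i\bmod2,\pm)$. The \emph{slot} of $\gamma$ is the set where $2^j\vartheta$ lies, modulo $1$, in the corresponding interval. Doubling maps $(\frac25,\frac35)$ into its complement modulo $1$. So the sets $\operatorname{supp}\chi_\gamma\times(\text{slot of }\gamma)$ are pairwise disjoint.

On each component of a slot we use the centred coordinate $\sigma=Q_j^{-1-h}\vartheta+\text{const}$, which ranges over $|\sigma|\le N/200$. In our units,
\begin{equation}\label{der}
\partial_t=\partial_\sigma-\eps\partial_{\hat\tau},\qquad \partial_r=\partial_R+\eps^{-0.01}\rho'(R)\partial_\sigma,\qquad \partial_z=\eps\partial_Z .
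\end{equation}
Thus $\partial_r$ lowers the order by at most $0.01$, and not at all on slow quantities.

\subsection{Phases and amplitudes}
For each $(j,\mathbf i)$ fix a point $x_\gamma$ of the annulus in $\operatorname{supp}\chi_\gamma$. In this subsection and the next, $s,f,\Lambda,|S|$ denote the values at $x_\gamma$. Let $\xi_0\ge1$ be a constant, to be fixed in Lemma \ref{match}, and set
\[
n_*^2=f\Lambda(1+\xi_0^2)^{-3/2},\qquad n_1=\pm n_*\xi_0,\qquad
\Big(\frac{n_2}{R_\gamma},n_3\Big)=n_*\Big(s^\perp\mp\frac s{N|S|}\Big).
\]
Move $n_2$ by at most $1/k$ so that $kn_2$ is a nonzero integer. With $G(x)=n_2\Omega+n_3w$, define
\[
\Phi_\gamma=k\Big(n_1R+n_2\theta+n_3\frac Z\eps-\sigma G+\eps^{-0.01}\int_{R_\gamma}^R\rho'G\,dR\Big),\qquad
\bn=\Big(n_1-\sigma\partial_RG,\ \frac{n_2}R,\ n_3\Big).
\]
The integral cancels the large term produced by $\partial_r$ in \eqref{der}. Using also Proposition \ref{back}, we find that
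\begin{equation}\label{eik}
\nabla\Phi_\gamma-k\bn\quad\text{and}\quad(\partial_t+u_B\cdot\nabla)\Phi_\gamma\quad\text{have order }0.49 .
\end{equation}
On $\operatorname{supp}\chi_\gamma$ we have $\partial_RG=(n_2/R,n_3)\cdot S(x)=\mp n_*/N+O(N^{-2})$. Hence
\begin{equation}\label{nn}
\bn=n_*(\xi e_r+s^\perp)+O(N^{-1}),\qquad \partial_\sigma\bn=O(N^{-1}),\qquad \xi=\pm(\xi_0+\sigma/N).
\end{equation}

For a velocity $be^{il\Phi_\gamma}$ and a pressure $\pi e^{il\Phi_\gamma}$, with $l\in\mathbb Z\setminus\{0\}$, the principal part of the linearized equation with source $\mathsf e$ is
\begin{equation}\label{amp}
\partial_\sigma b+\mathsf Ab+l^2|\bn|^2b+ilk\pi\bn=-\mathsf e,\qquad \bn\cdot b=0,
\end{equation}
where $\mathsf Ab=-2\Omega b_\theta e_r+b_r(2\Omega e_\theta+S(x))$. It is a viscous form of the short wave equations of \cite{FV,LH}. The constraint is preserved exactly when
\begin{equation}\label{pi}
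\pi=\frac{i\,\big(\bn\cdot(\mathsf Ab+\mathsf e)-\partial_\sigma\bn\cdot b\big)}{lk|\bn|^2}.
\end{equation}
With this choice \eqref{amp} is a linear differential equation in $\sigma$, with parameter $x$. Put
\[
\lambda=\frac{f\Lambda}{\sqrt{1+\xi^2}},\qquad P_\gamma(\sigma)=\exp\int_0^\sigma\big(\lambda-n_*^2(1+\xi^2)\big)\,d\sigma .
\]
The integrand vanishes at $\sigma=0$, and its derivative is comparable to $-1/N$. Therefore
\begin{equation}\label{gauss}
e^{-C\sigma^2/N}\le P_\gamma\le e^{-\sigma^2/(CN)} .
\end{equation}
Since $N\asymp|\log q|^2$, $P_\gamma$ is smaller than any power of $q$ for $|\sigma|\ge N/400$.

\begin{lemma}\label{odelem}
For $\sigma'\le\sigma$, the propagator of \eqref{amp} from $\sigma'$ to $\sigma$ has norm at most $CP_\gamma(\sigma)/P_\gamma(\sigma')$. For $l=\pm1$ and $\mathsf e=0$ there is a real solution $b_\gamma$, with all derivatives $O(N^mP_\gamma)$, such that
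\begin{equation}\label{pol}
b_\gamma=y\big(e_r-\xi s^\perp-\Lambda\sqrt{1+\xi^2}\,s\big)+O(P_\gamma/N),\qquad y\asymp P_\gamma .
\end{equation}
\end{lemma}
\begin{proof}
Freeze $\mathsf A$ at $x_\gamma$ and let $b=b_1(e_r-\xi s^\perp)+b_2s$. Then
\[
(e_r-\xi s^\perp)\cdot\mathsf Ab=fb_2,\qquad s\cdot\mathsf Ab=(|S|-f)b_1=f\Lambda^2b_1 .
\]
So the projection of $-\mathsf A$ to the plane $(\xi e_r+s^\perp)^\perp$ has the eigenvalues $\lambda$ and $-\lambda$. The eigenvectors are $e_r-\xi s^\perp-\Lambda\sqrt{1+\xi^2}\,s$ and $e_r-\xi s^\perp+\Lambda\sqrt{1+\xi^2}\,s$. Use their projections onto $\bn^\perp$ as a basis, with coordinates $Y=(y_1,y_2)$. By \eqref{nn}, the homogeneous equation becomes
\[
\partial_\sigma Y=\big(\operatorname{diag}(\lambda,-\lambda)-l^2|\bn|^2+O(N^{-1})\big)Y .
\]
We have $l^2|\bn|^2\ge n_*^2(1+\xi^2)-C/N$, and the interval has length less than $N$. The bound on the propagator follows.

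Now take $l=\pm1$ and $Y=(P_\gamma,0)$ at the left endpoint. Then $|Y|\le CP_\gamma$, and $\partial_\sigma(y_2/P_\gamma)=-2\lambda y_2/P_\gamma+O(N^{-1})$. As $\lambda$ is bounded below, $y_2=O(P_\gamma/N)$. It follows that $\partial_\sigma(y_1/P_\gamma)=O(N^{-1})y_1/P_\gamma+O(N^{-2})$, so $y_1\asymp P_\gamma$. All derivatives of the coefficients are $O(N^m)$. The derivatives of $b_\gamma$ are then bounded by differentiating the equation and using Duhamel's formula.
\end{proof}

\subsection{Waves}
Let $\cW^\alpha$ be the class of real sums
\[
\sum_\gamma\sum_{0<|l|\le l_0}b_{\gamma,l}\,e^{il\Phi_\gamma},
\]
where $l_0$ is finite. The amplitudes are smooth, independent of $\theta$, and supported in the closed annulus and in $\operatorname{supp}\chi_\gamma\times(\text{slot of }\gamma)$. They satisfy the bounds of order $\alpha$ with an additional factor $\zeta^{1/2}d^{-m}P_\gamma$, uniformly in $\gamma$. Such sums have zero mean in $\theta$. Different labels have disjoint supports, so
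\[
\cW^\alpha\cW^\beta\subset\cW^{\alpha+\beta}+\cM^{\alpha+\beta},\qquad \cM^\alpha\cW^\beta\subset\cW^{\alpha+\beta}.
\]
A derivative lowers the order of a wave by at most $\frac12$. If $W\in\cW^\alpha$ is divergence free, so is each of its terms, and then $l\nabla\Phi_\gamma\cdot b_{\gamma,l}=i\dive b_{\gamma,l}$ has order $\alpha-0.01$. Hence for $W'\in\cW^\beta$ and $V\in\cM^\beta$,
\begin{equation}\label{prod}
W\cdot\nabla W'\in\cW^{\alpha+\beta-0.01}+\cM^{\alpha+\beta-0.01},\qquad
V\cdot\nabla W+W\cdot\nabla V\in\cW^{\alpha+\beta-0.5}.
\end{equation}
By \eqref{pert}, a correction of order $\alpha$ changes $\cN-\cN^0$ only by terms in $\cW^{\alpha+10}+\cM^{\alpha+10}$. These are smaller than all the errors listed below, and we shall not mention them again.

\begin{lemma}\label{wave}
Let $\mathsf E\in\cW^\alpha$ have amplitudes $\mathsf e_{\gamma,l}$. Let $b_{\gamma,l}=\overline{b_{\gamma,-l}}$ be solutions of \eqref{amp} with these sources, on the slots. Assume that they are supported in $\operatorname{supp}\chi_\gamma$ and satisfy the bounds of $\cW^\alpha$. Put $\tilde\chi=\chi(200|\sigma|/N)$. Then there are a curl $W\in\cW^\alpha$ and a pressure $p'\in\cW^{\alpha+1/2}$ such that
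\[
W-\sum\tilde\chi\, b_{\gamma,l}e^{il\Phi_\gamma}\in\cW^{\alpha+0.49},
\]
and the linearization of $\cN$ at $u_B$, applied to $(W,p')$, belongs to $-\mathsf E+\cW^{\alpha+0.49}+(\text{flat})$.
\end{lemma}
\begin{proof}
With $\pi$ given by \eqref{pi}, take
\[
W=\curl\sum\frac{i\tilde\chi\,\bn\times b_{\gamma,l}}{lk|\bn|^2}e^{il\Phi_\gamma},\qquad p'=\sum\tilde\chi\,\pi_{\gamma,l}e^{il\Phi_\gamma}.
\]
The first claim follows from $\bn\cdot b=0$, \eqref{der} and \eqref{eik}. Consider the operator $W\mapsto\partial_tW+u_B\cdot\nabla W+W\cdot\nabla u_B-\eps\Delta W$. By the same formulas and $\eps k^2=1$, it acts on amplitudes as $\partial_\sigma+\mathsf A+l^2|\bn|^2$, up to terms which raise the order by $0.49$. Likewise $\nabla p'$ has amplitudes $ilk\tilde\chi\pi\bn$ up to order $\alpha+0.49$. By \eqref{amp} the principal terms add up to $-\tilde\chi\mathsf e+(\partial_\sigma\tilde\chi)b$. This differs from $-\mathsf e$ by a flat term, by \eqref{gauss}.
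\end{proof}

\begin{lemma}[Matching the stress]\label{match}
For a suitable $\xi_0$ there is $W_0\in\cW^{1/2}$ with $\langle W_{0,r}W_{0,\tg}\rangle=T$. For every slow stress $T'\in\cM^\nu$ there is $W_1\in\cW^{\nu-1/2}$ with
\[
\langle W_{0,r}W_{1,\tg}+W_{1,r}W_{0,\tg}\rangle=T' .
\]
Both are sums of slow multiples of the fields $\tilde\chi b_\gamma\cos\Phi_\gamma$, so Lemma \ref{wave} applies to them with $\mathsf E=0$.
\end{lemma}
\begin{proof}
For the two labels $(j,\mathbf i,\pm)$ put $H_\pm=\frac12\langle\tilde\chi^2b_{\gamma,r}b_{\gamma,\tg}\rangle$. The mean in $\vartheta$ is $N^{-1}\int d\sigma$. So \eqref{gauss} and \eqref{pol} give
\[
H_\pm=-h_\pm\Big(\Lambda\sqrt{1+\xi_0^2}\,s\pm\xi_0s^\perp+O(N^{-1/2})\Big),\qquad h_\pm\asymp N^{-1/2}.
\]
As $\xi_0\to\infty$, the two principal directions tend to the edges of the cone $\{-T\cdot s>\Lambda|T\cdot s^\perp|\}$. By \eqref{cone} we can fix $\xi_0$, and then $q_0$, so that on $\operatorname{supp}\chi_\gamma$
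\[
T=y_+H_++y_-H_-,\qquad y_\pm\asymp N^{1/2}|T|\gtrsim\eps\zeta .
\]
The inverse of the matrix $(H_+,H_-)$ has all its derivatives $O(N^m)$. Write also $T'=y_+'H_++y_-'H_-$, and set
\[
W_0=\sum_\gamma\chi_\gamma\sqrt{y_\pm}\,\tilde\chi b_\gamma\cos\Phi_\gamma,\qquad
W_1=\sum_\gamma\chi_\gamma\frac{y_\pm'}{2\sqrt{y_\pm}}\,\tilde\chi b_\gamma\cos\Phi_\gamma .
\]
The bounds follow from $T\in\cM^1$ and the lower bound on $y_\pm$. The identities follow from the disjointness of the supports and from $\sum_{j,\mathbf i}\chi_\gamma^2=1$.
\end{proof}

\subsection{The iteration}
A \emph{state} is a pair $(u,p)$ with $u=u_B+W+V$ and $p-p_B\in\cW^0+\cM^0$, where $W$ and $V$ are divergence free and
\begin{equation}\label{state}
W-W_0\in\cW^{0.8},\qquad V\in\cM^{0.9},\qquad \int r^2\langle V_\theta\rangle\,dr=\int rc\,\langle V_z\rangle\,dr=0 .
\end{equation}
We write its residual as
\[
\cN(u,p)=E^w+\widetilde E+\overline E+(\text{flat}),
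\]
where $E^w$ is a wave, $\overline E$ is slow, and $\widetilde E$ is axisymmetric with zero mean in $\vartheta$. To the functions $J_\theta,J_z$ of Proposition \ref{back} we add the corresponding integrals $\int\langle B(u,p)-B(u_B,p_B)\rangle\,dr$, and we keep their names. By \eqref{cons}, \eqref{mom} and the last two conditions in \eqref{state}, every state satisfies, up to flat terms,
\begin{equation}\label{mom2}
\int r^2\overline E_\theta\,dr=\partial_zJ_\theta,\qquad \int r\overline E_z\,dr=\partial_zJ_z .
\end{equation}
A state has \emph{level $\nu$} if $E^w\in\cW^{\nu-0.4}$, if $\widetilde E,\overline E\in\cM^\nu$, and if $J=(J_\theta,J_z)$ has order $\nu$.

\begin{prop}\label{iter}
There is a state of level $1.3$. A state of level $\nu\ge1.3$ can be turned into one of level $\nu+0.3$ by corrections of order at least $\nu-\frac12$.
\end{prop}
\begin{proof}
We first record, from \eqref{prod} and \eqref{state}, the side effects of a correction.
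\begin{itemize}
\item[(a)] A wave of order $\alpha\ge0.8$ given by Lemma \ref{wave} changes the residual by $-\mathsf E$, plus terms in $\cW^{\alpha+0.4}+\cM^{\alpha+0.49}$ and flat terms. It changes $J$ by terms of order $\alpha+0.5$.
\item[(b)] Let $V',p'\in\cM^\beta$ with $\beta\ge0.9$, $\dive V'=0$ and $V_r'\in\cM^{\beta+1}$. They change the residual by
\[
\big(\partial_rp'-2\Omega V'_\theta,\ \partial_\vartheta V'_\theta,\ \partial_\vartheta V'_z\big),
\]
plus terms in $\cW^\beta+\cM^{\beta+0.89}$. Up to order $\beta+0.9$, they change $J$ by
\[
\Big(\int r^2\langle wV'_\theta+vV'_z\rangle\,dr,\ \int r\langle2wV'_z+p'\rangle\,dr\Big).
\]
\end{itemize}
Start from a state of level $\nu\ge1.3$. In each step, $E$ and $J$ denote the current errors.

\emph{Step 1: the waves.} Solve \eqref{amp} with the amplitudes of $E^w$ as sources, and with $b=0$ at the left end of each component of the slots. By Lemma \ref{odelem} and Duhamel's formula, applied also to the differentiated equation, the solutions satisfy the bounds of $\cW^{\nu-0.4}$. They keep the support in $x$ and the periodicity of the sources. Add the wave given by Lemma \ref{wave}. By (a), now $E^w\in\cW^\nu$, and the other errors still have order $\nu$.

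\emph{Step 2: the slow tangential error.} By \eqref{mom2}, the two moments of $\overline E_\tg$ have order $\nu+1$. Remove them with multiples of a bump and integrate in $r$. This gives a slow $T'\in\cM^\nu$ with $\overline E_\tg+\cD T'\in\cM^{\nu+1}$. Add the wave $W'$ obtained from $W_1$ by Lemmas \ref{match} and \ref{wave}. It has order $\nu-\frac12\ge0.8$. By \eqref{cons}, up to $\cM^{\nu+1}$ the change of $\overline E_\tg$ is
\[
\cD\langle W_rW'_\tg+W'_rW_\tg+W'_rW'_\tg\rangle\in\cD T'+\cM^{\nu+0.3}.
\]
Here we used $W-W_0\in\cW^{0.8}$ and $2\nu-1\ge\nu+0.3$. With $\beta=\nu-0.01$, (a) now gives
\begin{equation}\label{half}
E^w\in\cW^{\nu-0.1},\qquad \overline E_\tg\in\cM^{\nu+0.3},\qquad \widetilde E,\ \overline E_r\in\cM^\beta,\qquad J\text{ of order }\beta .
\end{equation}

\emph{Step 3: the fast axisymmetric error.} On functions with zero mean in $\vartheta$, let $\partial_\vartheta^{-1}$ be the primitive with zero mean. It preserves the order, because the period is $O(N)$ in the unit of time. Let $\mathcal I=(\rho'\partial_\vartheta)^{-1}$, and let $\partial_r^0$ be the radial derivative at fixed $\vartheta$. By \eqref{der}, $\partial_r^0\mathcal I$ raises the order by $0.01$. So $\mathcal J=\mathcal I\sum_{n=0}^{99}(-\partial^0_r\mathcal I)^n$ satisfies $\partial_r\mathcal J=1-(\partial_r^0\mathcal I)^{100}$, and the last operator raises the order by one. Add the correction with swirl, stream function and pressure
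\[
V'_\theta=-\partial_\vartheta^{-1}\widetilde E_\theta,\qquad \psi'=-\mathcal J\big(r\partial_\vartheta^{-1}\widetilde E_z\big),\qquad p'=\mathcal J\big(2\Omega V'_\theta-\widetilde E_r\big).
\]
All three have zero mean, so \eqref{state} is preserved. By (b), \eqref{half} still holds and now $\widetilde E\in\cM^{\beta+0.89}$.

\emph{Step 4: the slow radial error and the fluxes.} By Proposition \ref{adapt} iv), there is a slow combination of bumps $V'_\tg\in\cM^\beta$ on which the differentials $\dot M_i$ of the total moments take the values
\[
\dot M_1=\dot M_2=\dot M_6=0,\qquad \dot M_3=-J_\theta,
\]
\[
\dot M_4=-J_z-\tfrac12\int r^2\overline E_r\,dr,\qquad \dot M_5=\int\overline E_r\,dr .
\]
Since $\dot M_1=0$, its stream function is supported in $I$, and $V_r'\in\cM^{\beta+1}$. The conditions \eqref{state} are preserved, because $\int r^2V'_\theta\,dr=\dot M_2$ and $\int rcV'_z\,dr=\dot M_1-\kappa\dot M_6$. The choice of $\dot M_5$ ensures that
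\[
p'=\int_0^r(2\Omega V'_\theta-\overline E_r)\,dr
\]
belongs to $\cM^\beta$. An integration by parts gives
\[
\int r(2wV'_z+p')\,dr=\dot M_4+\tfrac12\int r^2\overline E_r\,dr=-J_z .
\]
By (b), adding $(V',p')$ cancels $\overline E_r$ and $J$ up to order $\beta+0.89$. The new state has level $\nu+0.3$.

\emph{The first state.} Add to $(u_B,p_B)$ the wave obtained from $W_0$ by Lemma \ref{wave}. It differs from $W_0$ by an element of $\cW^{0.99}$. By Lemma \ref{match} and \eqref{cons} it cancels $-\cD T$ and leaves $\overline E_\tg\in\cM^{1.49}$. By \eqref{prod} and Proposition \ref{back}, all the other errors have order $0.99$. So \eqref{half} holds with $\nu=1$, and Steps 3 and 4 give a state of level $1.3$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
Proposition \ref{iter} gives states $(u_n,p_n)$ whose levels tend to infinity. They are all defined for the same $q_0$, since every step solves a linear problem with fixed coefficients. Substitute \eqref{subst}. The weights make the corrections smooth across the edges of the annulus.

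The increment from the state $n-1$ to the state $n$ is given by a vector potential, an axisymmetric swirl and a pressure; a stream function $\psi$ has the potential $r^{-1}\psi e_\theta$. Call this triple $\Theta_n$. In the original variables each derivative costs at most $q^{-2}$. So there are numbers $g_n$, increasing to infinity, with $|\partial^m\Theta_n|\le C_{n,m}q^{g_n-2m}$ for all $m$. Choose $q_n$ decreasing to $0$ so fast that
\[
\big|\partial^m\big(\chi(q/q_n)\Theta_n\big)\big|\le2^{-n}q^{g_n-1-2m}\qquad(m\le n),
\]
and add $\sum_n\chi(q/q_n)\Theta_n$ to the triple of the first state.

The sum is locally finite on $\mathcal O$. It defines a smooth pair $(u,p)$ with the stated form and bounds. For $n\ge m+3$ and $q<q_n/2$, the derivatives of order $m$ of $\cN(u,p)-\cN(u_n,p_n)$ are $O(q^{g_n-C_m})$, with $C_m$ independent of $n$. Those of $\cN(u_n,p_n)$ also vanish to an order which tends to infinity with $n$. Hence $\cN(u,p)$ is flat. \qed

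\section{Proof of the blow-up theorem}\label{end}

Let $\Psi,\tilde v,p$ be given by Theorem \ref{local}. For small $\ell>0$ set
\[
\varphi=\chi(\tau/\ell)\,\chi(r^2/\ell)\,\chi(z^2/\ell^{2D}),\qquad u^\ell=\curl(\varphi\Psi)+\varphi\tilde ve_\theta,\qquad p^\ell=\varphi p,
\]
and extend these fields by zero to $M$. The field $u^\ell$ is divergence free, is supported in a fixed compact subset of $\mathcal V$, and vanishes for $t\le1-\ell$.

Define $F=\cN(u^\ell,p^\ell)^\sharp$. It is smooth on $\{t\le1\}$ away from $(1,o)$. Near that point $\varphi=1$, so $F$ is flat. Hence $F$ is smooth on $\{t\le1\}$. By Borel's lemma it extends smoothly to $t>1$, with support in an arbitrarily short time interval.

Where $\varphi$ is locally equal to $1$, $F$ is bounded independently of $\ell$. On the rest of its support $q+r^2\asymp\ell$. There the bounds of Theorem \ref{local} and Lemma \ref{ext} give $|F|\le C\ell^{-2A-\frac12-2h}$. The support has duration $\ell$ and volume $O(\ell^{1+D})$, so
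\[
\int_0^1\|F\|_{L^2}\,dt\le C\ell^{\frac14-\frac92h}.
\]
This tends to zero with $\ell$, and we can arrange $\|F\|_{L^1L^2}\le\delta$. We now write $(u,p)$ for $(u^\ell,p^\ell)$.

For $t<1$ the solution is smooth and compactly supported, so \eqref{energy} holds with equality. This gives $\|u(t)\|_{L^2}\le\|F\|_{L^1L^2}$. The identity $\frac12\|\mathcal L_ug\|_{L^2}^2=\|\nabla u\|_{L^2}^2-\int\Ric(u,u)$ then completes the proof of i).

For ii), consider the set $|z|\le\tau^D$, $C_1\tau\le r^2\le2C_1\tau$. If $C_1$ is large, it lies in $X\ge X_+$. For small $\tau$ we have there $|u|=r\Omega_{\rm out}\asymp\tau^{-A}$, since $H_0>0$. The volume of the set is comparable to $\tau^{1+D}$, and $1+D-3A=-4h$. This gives both lower bounds.

For iii), let $u'$ be a Leray solution. On $[0,t]$ with $t<1$, $u$ is an admissible test field and $p$ has compact support. Combining the weak formulation for $u'$, the equation for $u$ and the two energy relations, we get
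\[
\|(u'-u)(t)\|_{L^2}^2\le2\int_0^t\|\nabla u\|_{L^\infty}\|u'-u\|_{L^2}^2 .
\]
By Gronwall's lemma $u'=u$ on $[0,1)$. Theorem \ref{main} is proved. \qed

\section{Remarks on the role of the curvature}\label{rem}

The constant $\Gamma$ in \eqref{gap} has a direct meaning. For a solution supported in the chart, the derivative of the momentum $\int_Mg(u,\partial_z)$ is $\int_Mg(F,\partial_z)$. So this momentum is smooth up to $t=1$. For the Euclidean profile placed in the metric \eqref{metric}, formula \eqref{gap} gives instead
\[
\int_{-z_0}^{z_0}\int rc\,w^*\,dr\,dz=\kappa\Gamma(1-t)^{2-2h}+(\text{a smooth function of }t).
\]
When $\kappa\Gamma\ne0$, the singular term would have to be balanced by a flow outside the vortex. Proposition \ref{adapt} removes it inside the vortex. This is possible because $\Gamma$ is not continuous for the $C^1$ norm in $\eta$, while the cone condition is open for that norm.

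The blow-up does not depend on the choice of the viscous operator. In constant curvature, the operators built on the Bochner and Hodge Laplacians have the form $L+b$ with $b$ constant. For such an operator, $\partial_t$ becomes $\partial_t-b$ in \eqref{cons}, in \eqref{swirl} and in the definition of $J_z$. The new term is of the type allowed in \eqref{pert} and in Lemma \ref{ext}. In the angular momentum step of Proposition \ref{back} one decomposes $e^{-bt}G$ instead of $G$ and multiplies the result by $e^{bt}$. The rest of the construction is unchanged.

Two questions are left open. The force in Theorem \ref{main} vanishes to infinite order at the singular point, but it is not zero, and we prove nothing about blow-up without force. We also use the two Killing fields $\partial_\theta$ and $\partial_z$ in an essential way. The proof therefore does not cover an arbitrary manifold of the class considered in \cite{P}.

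\end{document}
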